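\documentclass[a4paper,12pt]{article}
\usepackage{amsthm,amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\ket}[1]{|#1\rangle}

\begin{document}
\title{Avoiding the polynomial cost in the basis size when quantum computers
integrate many-body Coulomb dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The known quantum algorithms for electrons with the exact Coulomb interaction use a number of gates which grows like a power of the number $N$ of basis functions, the best one being $N^{1/3}$. As a consequence, approximating the continuous dynamics with error $\varepsilon$ costs a power of $1/\varepsilon$. In this paper both powers are removed. We write the interaction as a superposition of transmission conditions on planes and impose them as boundary values of the free subproblems, in a way that resembles a technique which Cano and Reguera devised for Lawson methods. For $n$ unit charges and time $t$, the propagator of the standard plane-wave Hamiltonian is then approximated in operator norm with $n^5(1+t)$ gates, up to polylogarithmic factors in $N$, $1/\varepsilon$ and the other parameters. The same count holds in the continuum for every localized initial state of finite energy.
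\end{abstract}

\section{Introduction}

Much work has been devoted to lowering the cost of integrating the electronic Schr\"odinger equation on a quantum computer. In first quantization, $\eta$ electrons in $N$ basis functions are stored in $O(\eta\log N)$ qubits \cite{Kas}, so that memory is no obstacle to a very fine resolution. The number of gates behaves much worse. For plane waves in a neutral cell of side $L$, Babbush, Berry, McClean and Neven \cite{BBMN} reached $\eta^3N^{1/3}t/L$ gates, up to logarithms, with the interaction picture algorithm of Low and Wiebe \cite{LW}. (This reads $\eta^{8/3}N^{1/3}t$ when $L^3$ is proportional to $\eta$.) That algorithm was compiled in detail in \cite{Su}. Later methods based on product formulas and on fast summation have lowered the power of $\eta$, but their bounds contain $N^{2/3}$ \cite{Bab,FMM}. As far as we know, $N^{1/3}$ is still the best dependence on the basis size, and it has remained open whether some power of $N$ is necessary.

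The question matters because wave functions have cusps where two charges meet. The error in space therefore decays only algebraically with $N$, and a power of $N$ in the cost becomes a power of $1/\varepsilon$. The high-precision algorithms in \cite{KWBA,CLLLZ} replace the Coulomb potential by a bounded one. Product formulas can be analysed with the true potential, but they suffer from order reduction \cite{BFHJY,BGSL}. For many particles, order $1/4$ is proved by Fang, Wu and Soffer \cite{FWS}. Fang and Wu \cite{FW} extend this to Strang splitting and obtain better orders, up to two, for special initial states. With any fixed order the cost is again a power of $1/\varepsilon$. Both of these papers point out that the methods which converge exponentially for bounded Hamiltonians bring operator norms back into the cost.

Our aim is to prove that no power of $N$ is needed. If $n$ is the number of electrons plus the total nuclear charge, we approximate the propagator of the Hamiltonian in \cite{BBMN,Su} with
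\begin{equation}\label{coste}
\Big(n+t\,\min\Big\{n^5,\ \frac{n^3N^{1/3}}{L}\Big\}\Big)\,\poly(b)
\quad\mbox{gates},\qquad b=\log_2\frac{nNL(2+t)}{\varepsilon}
\end{equation}
(Theorem \ref{teorglobal}). The error $\varepsilon$ is measured in operator norm, so nothing is assumed on the energy or the regularity of the state. Up to logarithms, (\ref{coste}) is never larger than the bound in \cite{BBMN}, and it is exponentially smaller as a function of $N$. It follows that Coulomb dynamics in $\mathbb R^{3\eta}$, without regularization and with all discretization errors included, can be simulated at a cost which is polynomial in $n$, almost linear in $t$ and polylogarithmic in $1/\varepsilon$ (Theorem \ref{teorcont}).

The method has a parallel in the work of Cano and Reguera \cite{CR} on Lawson methods \cite{Law}, which are the integrators associated with the interaction picture. In a reaction-diffusion problem, boundary data enter the semidiscrete equation through an operator $C_h$ whose norm blows up as the grid is refined. If that term is handled as an ordinary source, the error may contain the factor $\|C_h\|$. They impose instead suitable boundary values on the linear subproblems, take those values from the numerical solution when they are not data, and solve the subproblems exactly. Then $C_h$ only acts behind a function of the diffusion matrix $A_{h,0}$, and what matters is the bounded lifting $A_{h,0}^{-1}C_h$. Our problem has no boundary at first sight. However, the Coulomb potential is a superposition of Robin-type transmission conditions on planes, with total weight $O(\log N)$, and the factor $N^{1/3}$ is the squared norm of the trace on a plane. We bound an analogous lifting and show that it can be implemented by a circuit at a price comparable to its norm bound.

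Several ingredients are borrowed. Factorizing a perturbation around the free resolvent goes back to Birman, Schwinger and Kato \cite{Kato}, and sums like that of Lemma \ref{lemasuma} are standard for periodic dispersive equations \cite{Bou}. The circuit tools are taken from \cite{BC,BCCKS,GSLW,GR}, and dyadic envelopes for the Coulomb coefficients were used in \cite{BBMN}. The closest algorithms are that of Tong, An, Wiebe and Lin \cite{TAWL}, who precondition contour integrals with a free resolvent, and that of Kalev and Hen \cite{KH}, who evaluate the time integrals of the Dyson series exactly. In both, the cost still depends on a bound for the perturbation alone. What is new here is that the interaction is never implemented alone: the momentum transfers are generated with amplitudes which already contain the energy denominators.

Section 2 introduces the problem and the rules by which circuits are combined. Section 3 explains where the factor $N^{1/3}$ comes from. The new method is described in Section 4, where its local error, its circuit and its global error are studied in turn; the formula to be implemented is (\ref{final}). The continuous problem is treated in Section 5.

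\section{Preliminaries}

We use atomic units and consider $\eta\ge1$ electrons and some fixed nuclei. A nucleus of charge $\zeta$ is listed as $\zeta$ unit charges at the same point, and $n\ge2$ is the total number of unit charges. Thus $x_1,\dots,x_\eta\in\mathbb R^3$ are variables and $x_{\eta+1},\dots,x_n$ are given. The letter $a$ runs over the pairs $(i,j)$ with $i\le\eta$ and $i<j\le n$, whose number is $n_2\le n^2/2$. We put $s_a=1$ if $j\le\eta$ and $s_a=-1$ otherwise. In the periodic cell $[-L/2,L/2]^3$, $L\ge1$, the Hamiltonian is
\begin{equation}\label{ham}
\mathcal H_L=-\tfrac12\Delta+\mathcal V_L,\qquad
\mathcal V_L=\sum_a s_a\,v_L(x_i-x_j),\qquad
v_L(x)=\frac1{\pi L}\sum_{\nu\in\mathbb Z^3}\hat v(\nu)e^{2\pi\ii\nu\cdot x/L},
\end{equation}
where $\hat v(\nu)=|\nu|^{-2}$ for $\nu\ne0$ and $\hat v(0)=0$.

For an integer $K\ge1$, let $P$ be the orthogonal projection onto the span of the normalized plane waves $\ket p$ with $p=(p_1,\dots,p_\eta)\in G=\{-K,\dots,K\}^{3\eta}$. There are $N=(2K+1)^3$ basis functions per electron, and $H_{L,K}=P\mathcal H_LP$, acting on $\ell^2(G)$, is the Hamiltonian of \cite{BBMN,Su}, up to an additive constant. Our estimates hold on the whole of $\ell^2(G)$, so spin and antisymmetry need no separate treatment.

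It is convenient to rescale the cell to side $2\pi$, and we do so until the end of Section 4. Then $e^{-\ii tH_{L,K}}=e^{-\ii t'H}$ with $t'=2\pi^2t/L^2$, $H=T+V$ and
\begin{equation}\label{TV}
T\ket p=|p|^2\ket p,\qquad
V\ket p=g\sum_a\ \sum_{\nu:\ p+\nu_a\in G}c_a(\nu)\hat v(\nu)\ket{p+\nu_a},\qquad
g=\frac L{2\pi^3}.
\end{equation}
Here $p+\nu_a$ is obtained by adding $\nu$ to $p_i$ and, if $j\le\eta$, subtracting it from $p_j$. Besides, $c_a(\nu)=1$ if $j\le\eta$ and $c_a(\nu)=-e^{-\ii\nu\cdot x_j}$ otherwise. Only transfers with $|\nu|_\infty\le2K$ occur.

We fix $t>0$ and $0<\varepsilon<1$, and define $b$ by (\ref{coste}). The letter $C$ and the Landau symbol stand for absolute constants, and $\poly(b)$ means $Cb^C$. Circuits are made of one- and two-qubit gates and act on a register holding $p$ and on some ancillas. We use reversible classical arithmetic and \emph{computed rotations}. The latter are one-qubit unitaries whose entries are functions of a label of $O(b)$ bits, and can be evaluated to $r$ digits in time polynomial in $b$ and $r$. (The digits of $t$, $L$ and the nuclear positions are regarded as given.) By computing the angles, rotating conditionally on their digits and uncomputing, each of them is realized with error $2^{-Cb}$, for any fixed $C$, with $\poly(b)$ gates. We charge them that cost and treat them as exact until the proof of Theorem \ref{teorglobal}.

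A circuit \emph{encodes an operator $X$ with factor $\alpha$} if it acts as $X/\alpha$ when its input ancillas are set to zero and its output ancillas are projected onto zero. The operator may be rectangular, and bit strings which are not valid labels are discarded by a flag. The following rules are well known \cite{BCCKS,GSLW}.

\begin{enumerate}
\item[(C1)] A diagonal operator with efficiently computable entries of modulus at most $1$ is encoded with factor $1$, by a computed rotation of a flag qubit. In particular, a factor can always be increased.

\item[(C2)] The reversed circuit encodes $X^*$ with the same factor. Products are encoded by concatenation with fresh ancillas, and the factors multiply.

\item[(C3)] If a square matrix $B$ is encoded with factor $1/2$, then $\sum_{l=0}^MB^l$ is encoded with factor $2$ through $M$ controlled uses of that circuit. For this, a counter is prepared with amplitudes proportional to $2^{-l/2}$, $l$ copies are applied, and the preparation is undone.

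\item[(C4)] Suppose that $X$ is encoded with factor $\alpha\ge1$ and $\|X-U\|\le\delta$, with $U$ unitary on $\ell^2(G)$. Then there is a circuit $\mathcal U$ such that
\[
\|\mathcal U(f\otimes\ket0)-Uf\otimes\ket0\|\le\sqrt{2\pi\delta}\,\|f\|,\qquad f\in\ell^2(G).
\]
It uses $O(\alpha)$ times the encoding, its inverse, and the test that $p\in G$ and the ancillas vanish.
\end{enumerate}
Rule (C4) is robust oblivious amplitude amplification \cite{GSLW}. That theorem states that, if $q$ is odd and the encoded block is within $\delta'$ of $\sin(\frac\pi{2q})U$, then $q$ uses give a block within $2q\delta'$ of $U$. We increase $\alpha$ to $1/\sin\frac{\pi}{2q}$ with $q=O(\alpha)$, so that $2q\delta'\le\pi\delta$. For $\|f\|=1$, the square of the distance in (C4) is then $2-2\operatorname{Re}\langle Uf\otimes\ket0,\mathcal U(f\otimes\ket0)\rangle\le2\pi\delta$.

All the superpositions that we need are supplied by the next result.

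\begin{lemma}\label{lemaprep}
Let $x$ be a label of $O(b)$ bits and $I$ an interval of $O(b)$-bit integers. Let $d_x(m)>0$, $m\in I$, be dyadic rationals with $O(b)$ digits, exactly computable in time $\poly(b)$. Assume that $I$ can be cut, in time $\poly(b)$, into at most four intervals on which $d_x$ is monotone, and that $\sum_{m\in I}1/d_x(m)\le s$ for all $x$, with $s$ given. Then
\[
\ket x\mapsto\sum_{m\in I}d_x(m)^{-1/2}\ket{x,m}
\]
is encoded with factor $\sqrt{2s}$ and $\poly(b)$ gates.
\end{lemma}

\begin{proof}
Let $\underline d_x(m)$ be the largest integer power of $2$ not exceeding $d_x(m)$. It is constant on each of $O(b)$ intervals, whose ends are found by bisection. Hence the sum of $1/\underline d_x$ over any subinterval of $I$ can be computed exactly in time $\poly(b)$, and the total sum satisfies $s_x\le2s$. As in \cite{GR}, we prepare the unit vector $\sum_m(s_x\underline d_x(m))^{-1/2}\ket m$ one binary digit at a time: the conditional probability of each digit of $m-\min I$, given the more significant ones, is a quotient of two such sums. Finally we multiply by $(s_x\underline d_x(m)/(2s\,d_x(m)))^{1/2}\le1$, using (C1).
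\end{proof}

\section{Classical approach: Treating the interaction as a source term}

With the change of variables of Lawson methods, and $V(s)=e^{\ii sT}Ve^{-\ii sT}$, a step of size $k$ is approximated by
\begin{equation}\label{dyson}
e^{-\ii kT}\sum_{l=0}^M(-\ii)^l\int_{0<s_1<\dots<s_l<k}V(s_l)\cdots V(s_1)\,ds_1\cdots ds_l .
\end{equation}
In \cite{LW,BBMN,Su} the integrals are replaced by quadrature rules, and $V$ is applied at the nodes. If $V$ is encoded with factor $\alpha$, the result is encoded with factor about $e^{k\alpha}$. One therefore takes $k$ of size $1/\alpha$, which means about $\alpha t'$ steps. Since $\alpha\ge\|V\|$, no better encoding of $V$ can remove the power of $N$, even for hydrogen.

\begin{theorem}\label{teorclas}
If $\eta=1$ and $n=2$, then $\|V-cI\|\ge gK/3$ for every $c\in\mathbb R$.
\end{theorem}

\begin{proof}
The expectation of $V$ in the plane wave $p=0$ vanishes. In the unit vector $N^{-1/2}\sum_pe^{-\ii p\cdot x_2}\ket p$ it equals
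\[
-\frac gN\sum_{p\ne p'}\frac1{|p-p'|^2}\le-g\,\frac{N-1}{12K^2}\le-\frac{2gK}3 .
\]
One of these two values is at distance at least $gK/3$ from $c$.
\end{proof}

As $gKt'=Kt/(\pi L)$, this accounts for the factor $N^{1/3}t/L$ in \cite{BBMN}. The product $k\|V\|$ plays here the part of $k\|C_h\|$ in \cite[Section 3.2]{CR}.

\section{Suggested approach: Treating the interaction as a boundary condition}

\subsection{Searching for the boundary values}

We split positions and transfers as $x_i=(y_i,x_i')$ and $\nu=(m,\mu)$, where $y_i$ and $m$ are the first components. All tori carry their normalized Haar measure. For $\mu\in\mathbb Z^2$, let
\[
\rho_\mu(y)=\sum_{m\in\mathbb Z}\hat v(m,\mu)e^{\ii my},\qquad w_\mu=\frac2{1+|\mu|_\infty^2}.
\]
If $\mu\ne0$, then $\rho_\mu$ is the Green function of $-d^2/dy^2+|\mu|^2$ on the circle. It is positive and its mean is $|\mu|^{-2}\le w_\mu$. The function $\rho_0$ is real and its $L^2$ norm is $\pi^2/\sqrt{45}<2$. Therefore, for all $m$ and $\mu$,
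\begin{equation}\label{peso}
|\hat v(m,\mu)|\le\int|\rho_\mu(y)|\,dy\le w_\mu .
\end{equation}
From now on $\mu$ is restricted to $|\mu|_\infty\le2K$. There are $8r$ points with $|\mu|_\infty=r\ge1$, so
\begin{equation}\label{lambda}
\sum_\mu w_\mu\le W:=18+16\ln(2K),\qquad\mbox{and we set}\quad\lambda=g\,n_2W .
\end{equation}

For $a=(i,j)$, consider the plane $\Gamma_{a,y}=\{y_i-y_j=y\}$, parametrized by all the electronic coordinates except $y_i$. Let $\partial_{a,y}f$ be the restriction to it of the trigonometric polynomial $f\in\ell^2(G)$. The space $\mathcal Y$ of boundary values consists of the families $\xi_{a,\mu,y}\in L^2(\Gamma_{a,y})$ with norm
\[
\|\xi\|_{\mathcal Y}^2=g\sum_{a,\mu}\int|\rho_\mu(y)|\,\|\xi_{a,\mu,y}\|^2\,dy .
\]
The boundary operator $\partial:\ell^2(G)\to\mathcal Y$ is $(\partial f)_{a,\mu,y}=\partial_{a,y}f$. We denote by $\Sigma$ the contraction of $\mathcal Y$ which multiplies each component by $s_a\operatorname{sign}\rho_\mu(y)\,e^{\ii\mu\cdot(x_i'-x_j')}$. Now $V$ is the Galerkin matrix of the function $g\sum_{a,\mu}s_a\rho_\mu(y_i-y_j)e^{\ii\mu\cdot(x_i'-x_j')}$. Integrating first over each plane and then over $y$, we obtain
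\begin{equation}\label{factor}
V=\partial^*\,\Sigma\,\partial .
\end{equation}

A source $\partial_{a,y}^*\xi$ in the free equation is the Galerkin form of a prescribed jump of the normal derivative across $\Gamma_{a,y}$. So (\ref{factor}) says that the interacting problem is the free one, $\ii\dot u=Tu+\partial^*\xi$, with the Robin-type condition $\xi=\Sigma\partial u$. These boundary values are not data, and we take them from the previous approximation. Starting from $f$, we solve exactly the free problems
\begin{equation}\label{subprob}
\left\{\begin{array}{rcl}
\ii\dot u_r(s)&=&Tu_r(s)+\partial^*\xi_r(s),\\
u_r(0)&=&f,
\end{array}\right.
\qquad \xi_0=0,\quad\xi_{r+1}=\Sigma\,\partial u_r ,
\end{equation}
for $r=0,\dots,M$, and the result of one step is $S_Mf=u_M(k)$. This is the same operator as (\ref{dyson}) with exact integrals. The advantage of the form (\ref{subprob}) is that $\partial^*$ is always followed by the solution operator of the free problem, and the two can be estimated and implemented together.

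To estimate them, we take a parameter $\gamma\ge1$ and define
\begin{equation}\label{theta}
\sigma=\min\Big\{\frac{10}{\sqrt\gamma},\frac{4K+1}\gamma\Big\},\qquad
\theta=\lambda\sigma,\qquad
d_z(p)=\max\big\{\gamma,\ \big|\operatorname{Re}z-|p|^2\big|\big\},
\end{equation}
for $z\in\mathbb C$ and $p\in\mathbb Z^{3\eta}$. We will use twice that, if $F\ge0$ is first nondecreasing and then nonincreasing, comparison with the integral gives
\begin{equation}\label{unimodal}
\kappa\sum_{m\in\mathbb Z}F(\kappa m)\le\kappa\max F+\int_{\mathbb R}F,\qquad\kappa>0 .
\end{equation}

\begin{lemma}\label{lemasuma}
For every $z\in\mathbb C$, $p\in\mathbb Z^{3\eta}$, $a$ and $\mu$,
\[
\sum_{|m|\le2K}\frac1{d_z(p+(m,\mu)_a)}\le\sigma .
\]
\end{lemma}

\begin{proof}
The bound $(4K+1)/\gamma$ is clear. The function $q(m)=|p+(m,\mu)_a|^2-\operatorname{Re}z$ is a real quadratic polynomial with leading coefficient $1$ or $2$. If $r_1,r_2$ are the real parts of its roots, then $|q(m)|\ge\min\{(m-r_1)^2,(m-r_2)^2\}$. Each term of the sum is thus at most $F(m-r_1)+F(m-r_2)$, with $F(x)=1/\max\{\gamma,x^2\}$. By (\ref{unimodal}), the sum does not exceed $2(\gamma^{-1}+4\gamma^{-1/2})\le10\gamma^{-1/2}$.
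\end{proof}

From (\ref{TV}) and (\ref{peso}), $\|T\|=3\eta K^2$ and $\|V\|\le(4K+1)\lambda$. We take
\begin{equation}\label{Lambda}
\Lambda\ge2\big(3\eta K^2+(4K+1)\lambda+\gamma\big),\qquad\ell=3+2\ln(2\Lambda/\gamma),
\end{equation}
and call $\mathcal C$ the positively oriented boundary of the rectangle $|\operatorname{Re}z|\le\Lambda$, $|\operatorname{Im}z|\le\gamma$. It encloses the spectra of $T$ and $H$, and
\begin{equation}\label{adm}
\big|z-|p|^2\big|\ge d_z(p),\qquad z\in\mathcal C,\quad p\in G .
\end{equation}
With the principal square root, we put
\[
D_z=(z-T)^{-1/2},\qquad B_z=D_zVD_z,
\]
and denote by $D_z(p)$ the diagonal entries of $D_z$.

\begin{theorem}\label{teorlift}
For $z\in\mathcal C$, $\|\partial D_z\|^2\le\theta$, $\|D_z\partial^*\|^2\le\theta$ and $\|B_z\|\le\theta$.
\end{theorem}

\begin{proof}
Fix $a$ and $y$, and split $G$ into lines $\{p+(m,0)_a:m\in\mathbb Z\}\cap G$. The traces on $\Gamma_{a,y}$ of the plane waves have norm one, and they are orthogonal when the waves belong to different lines. The Cauchy--Schwarz inequality on each line, (\ref{adm}) and Lemma \ref{lemasuma} give
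\[
\|\partial_{a,y}D_zf\|^2\le\sum_{\rm lines}\Big(\sum_{p\in\rm line}\frac1{d_z(p)}\Big)\Big(\sum_{p\in\rm line}|f_p|^2\Big)\le\sigma\|f\|^2 .
\]
By (\ref{peso}) and (\ref{lambda}), the total weight in the norm of $\mathcal Y$ is at most $\lambda$, which proves the first bound. The same argument applies to $\partial D_z^*=(D_z\partial^*)^*$. The last bound follows from (\ref{factor}).
\end{proof}

\begin{remark}
This is the counterpart of the bound for $A_{h,0}^{-1}C_h$ in \cite[(H2c)]{CR}. The trace alone satisfies $\|\partial_{a,y}\|^2=2K+1=N^{1/3}$, whereas $\|\partial_{a,y}D_z\|^2\le10\gamma^{-1/2}$ for every $K$. Since the bound is uniform in $\operatorname{Re}z$, no restriction on the energy will be needed.
\end{remark}

\subsection{Local error of the discretization in time}

Let
\begin{equation}\label{RM}
R_r(z)=\sum_{l=0}^r\big[(z-T)^{-1}V\big]^l(z-T)^{-1}=D_z\Big(\sum_{l=0}^rB_z^l\Big)D_z .
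\end{equation}
This is a rational function with poles in the spectrum of $T$. It satisfies $(z-T)R_r=I+VR_{r-1}$, where $R_{-1}=0$, and $zR_r(z)\to I$ as $z\to\infty$. Hence the solutions of (\ref{subprob}) are
\begin{equation}\label{contorno}
u_r(s)=\frac1{2\pi\ii}\int_{\mathcal C}e^{-\ii sz}R_r(z)f\,dz .
\end{equation}

\begin{theorem}\label{teorlocal}
If $0<k\le1/\gamma$ and $\theta\le1/2$, then $\|S_M-e^{-\ii kH}\|\le3\ell\,\theta^{M+1}$.
\end{theorem}

\begin{proof}
On $\mathcal C$ we have $z-H=D_z^{-1}(I-B_z)D_z^{-1}$, and so
\[
(z-H)^{-1}-R_M(z)=D_zB_z^{M+1}(I-B_z)^{-1}D_z .
\]
Moreover, $|e^{-\ii kz}|\le e$ there. By Cauchy's formula, (\ref{contorno}) and Theorem \ref{teorlift}, for unit vectors $f$ and $f'$,
\[
|\langle f',(e^{-\ii kH}-S_M)f\rangle|\le\frac e\pi\,\theta^{M+1}\int_{\mathcal C}\|D_zf'\|\,\|D_zf\|\,|dz|
\le\frac e\pi\,\theta^{M+1}\max_{p\in G}\int_{\mathcal C}\frac{|dz|}{d_z(p)} .
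\]
Each vertical side contributes at most $2$ to the last integral. As $0\le|p|^2\le\Lambda$, each horizontal side contributes at most
\begin{equation}\label{intlog}
\int_{-2\Lambda}^{2\Lambda}\frac{dx}{\max\{\gamma,|x|\}}=\ell-1 .
\end{equation}
The result follows because $2\ell+2\le3\ell$ and $e<\pi$.
\end{proof}

\begin{remark}
For small $k$ and $\gamma=1/k$, the local error is at most $3\ell(10\lambda\sqrt k)^{M+1}$. Each update of the boundary values thus gains half an order in operator norm, with constants which depend only logarithmically on $K$.
\end{remark}

\subsection{Local error after the quadrature}

The number of quadrature nodes will enter the cost only through its logarithm, so the rectangle rule is enough. Let $0<\kappa\le1$ with $\Lambda/\kappa$ an integer, and let $\mathcal Z$ be the set of points $z=\omega\pm\ii\gamma$ with $\omega\in\kappa\mathbb Z\cap[-\Lambda,\Lambda)$. The formula that we implement is
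\begin{equation}\label{final}
\tilde S_M=\kappa\sum_{z\in\mathcal Z}e_z\,D_z\Big(\sum_{l=0}^MB_z^l\Big)D_z,\qquad
e_z=-\operatorname{sign}(\operatorname{Im}z)\,\frac{e^{-\ii kz}}{2\pi\ii}.
\end{equation}

\begin{theorem}\label{teorlocalfd}
Under the hypotheses of Theorem \ref{teorlocal},
\[
\|\tilde S_M-e^{-\ii kH}\|\le3\ell\,\theta^{M+1}+\frac{4\gamma}\Lambda+\frac{6\Lambda\kappa}{\gamma^2}.
\]
\end{theorem}

\begin{proof}
It suffices to compare (\ref{final}) with (\ref{contorno}). On the vertical sides, whose total length is $4\gamma$, the first expression in (\ref{RM}) gives $\|R_M(z)\|\le(\Lambda-\|T\|-\|V\|)^{-1}\le2/\Lambda$. Omitting them causes an error of at most $4\gamma/\Lambda$.

On the horizontal sides, $\|D_z\|^2\le1/\gamma$, so the $l$th term of $R_M$ has norm at most $\theta^l/\gamma$. Its derivative consists of $l+1$ terms, in each of which one resolvent $D_z^2$ is replaced by $-D_z(z-T)^{-1}D_z$. Therefore
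\[
\|R_M(z)\|\le\frac2\gamma,\qquad\|R_M'(z)\|\le\frac1{\gamma^2}\sum_{l\ge0}(l+1)\theta^l\le\frac4{\gamma^2},
\]
and the derivative of $e^{-\ii kz}R_M(z)$ is bounded by $6e/\gamma^2$. These sides have total length $4\Lambda$, so the error of the rectangle rule is at most $\frac1{2\pi}\cdot4\Lambda\cdot\frac\kappa2\cdot\frac{6e}{\gamma^2}\le6\Lambda\kappa/\gamma^2$.
\end{proof}

\subsection{Circuit for one step}

A small norm does not by itself give an encoding with a small factor. If $D_z$ and $V$ were encoded separately, the factor for $B_z$ would contain $\|V\|$ again. We therefore turn the proof of Theorem \ref{teorlift} into a circuit.

\begin{theorem}\label{teorcirc}
Assume that $\theta\le1/16$, $k\le1/\gamma$, $M=O(b)$, and that $\gamma$, $\Lambda$ and $1/\kappa$ are powers of $2$ of size $2^{O(b)}$. Then $\tilde S_M$ is encoded with factor $8\ell$ by a circuit with $n\poly(b)$ gates and $\poly(b)$ ancillas.
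\end{theorem}

\begin{proof}
We add a register for $z\in\mathcal Z$ and first encode $B=\bigoplus_zB_z$. Consider labels $(p,z,a,\nu)$ with $\nu=(m,\mu)$, $|\nu|_\infty\le2K$, and write $p'=p+\nu_a$. We define
\begin{equation}\label{X}
X\ket{p,z}=\sum_{a,\nu}\Big(\frac{g\,w_\mu}{d_z(p')}\Big)^{1/2}\ket{p,z,a,\nu}.
\end{equation}
(For fixed $a$ and $\mu$, the numbers $d_z(p')^{-1/2}$ bound the coefficients of the lifting $D_z\partial_{a,y}^*$ of the boundary value produced by $\ket p$.) Let $\Pi$ be the permutation which sends $(p,z,a,\nu)$ to $(p',z,a,-\nu)$ if $p'\in G$, and fixes it otherwise. Put $\psi_z(p)=d_z(p)^{1/2}D_z(p)$, and let $\Phi$ be the diagonal operator with entries
\[
\frac{c_a(\nu)\hat v(\nu)}{w_\mu}\,\psi_z(p)\,\psi_z(p')\quad\mbox{if }p'\in G,\qquad 0\quad\mbox{otherwise}.
\]
By (\ref{adm}), $|\psi_z(p)|\le1$, and then $\|\Phi\|\le1$ because of (\ref{peso}). For $p'\in G$,
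\[
X^*\ket{p',z,a,-\nu}=\Big(\frac{g\,w_\mu}{d_z(p)}\Big)^{1/2}\ket{p',z}.
\]
Multiplying the coefficients and comparing with (\ref{TV}),
\begin{equation}\label{XPX}
X^*\Pi\,\Phi X\ket{p,z}=g\sum_{a,\nu:\ p'\in G}c_a(\nu)\hat v(\nu)D_z(p')D_z(p)\ket{p',z}=B\ket{p,z}.
\end{equation}

We encode $X/\sqrt g$ by three applications of Lemma \ref{lemaprep}.
\begin{enumerate}
\item[(i)] The pairs $a$ are numbered lexicographically, and $\sum_a\ket a$ is produced with factor $\sqrt{2n_2}$.
\item[(ii)] The points $\mu$ are numbered along a square spiral, so that $1/w_\mu$ is monotone. By (\ref{lambda}), $\sum_\mu w_\mu^{1/2}\ket\mu$ is produced with factor $\sqrt{2W}$. This numbering, the previous one and their inverses are computable in time $\poly(b)$.
\item[(iii)] We compute the three coefficients of the polynomial $q(m)=|p+(m,\mu)_a|^2-\operatorname{Re}z$ and use them as the label $x$. The function $d_z(p')=\max\{\gamma,|q(m)|\}$ is monotone on at most four intervals. They are delimited by the vertex of $q$ and by its changes of sign, which are located by bisection on each side of the vertex. By Lemma \ref{lemasuma}, $\sum_md_z(p')^{-1/2}\ket m$ is produced with factor $\sqrt{2\sigma}$. The coefficients are then uncomputed.
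\end{enumerate}
So $X$ is encoded with factor $(8gn_2W\sigma)^{1/2}=\sqrt{8\theta}$. The permutation $\Pi$ is performed by computing a flag for $p'\in G$, conditionally updating $p$ and changing the sign of $\nu$, and uncomputing the flag, whose defining condition is preserved. By (\ref{XPX}), (C1) and (C2), $B$ is encoded with factor $8\theta\le1/2$. By (C3), $\sum_{l\le M}B^l$ is encoded with factor $2$.

It remains to sum over $z$. Let
\[
Y\ket p=\sum_{z\in\mathcal Z}\Big(\frac\kappa{d_z(p)}\Big)^{1/2}\ket{p,z}.
\]
As a function of $\omega=\operatorname{Re}z$, $d_z(p)$ is monotone on each side of $|p|^2$. By (\ref{unimodal}) and (\ref{intlog}), $\sum_\omega\kappa/d_z(p)\le\kappa/\gamma+\ell-1\le\ell$. Lemma \ref{lemaprep} with label $|p|^2$, and a Hadamard gate for the sign of $\operatorname{Im}z$, encode $Y$ with factor $2\sqrt\ell$. Let $\Psi$ and $\mathcal E$ be the diagonal operators with entries $\psi_z(p)$ and $e_z$. Both are contractions, and (\ref{final}) reads
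\[
\tilde S_M=Y^*\,\mathcal E\,\Psi\Big(\sum_{l=0}^MB^l\Big)\Psi\,Y .
\]
The total factor is $(2\sqrt\ell)^2\cdot2=8\ell$.

As for the cost, the only operations which involve more than $O(b)$ input bits are testing $p\in G$, computing $|p|^2$, reading or updating $p_i$ and $p_j$, and reading a nuclear position. Each of them is done by running once through the $n$ charges, with $\poly(b)$ gates for each one and a reusable workspace. The entries of $\Phi$, $\Psi$ and $\mathcal E$ are elementary functions of the quantities so obtained. The whole circuit contains $O(M+1)$ such operations and applications of Lemma \ref{lemaprep}, which gives the stated counts.
\end{proof}

\subsection{Global error and total cost}

We can now prove the main result.

\begin{theorem}\label{teorglobal}
Let $L\ge1$, $K\ge1$, $t>0$ and $0<\varepsilon<1$, and let the nuclear positions be arbitrary. There is an explicit circuit $\mathcal U$, with the number of gates in (\ref{coste}) and $O(\eta\log N)+\poly(b)$ qubits, such that
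\[
\|\mathcal U(f\otimes\ket0)-e^{-\ii tH_{L,K}}f\otimes\ket0\|\le\varepsilon\|f\|\qquad\mbox{for every }f\in\ell^2(G).
\]
\end{theorem}

\begin{proof}
Let $\gamma\ge1$ be the least power of $2$ with
\[
\gamma\ge\min\{(160\lambda)^2,\ 16\lambda(4K+1)\}.
\]
By (\ref{theta}), $\theta\le1/16$. We take $J=\lceil\gamma t'\rceil$ steps of size $k=t'/J\le1/\gamma$. Since $\lambda\le CLn^2W$, $t'=2\pi^2t/L^2$ and $L^{-2}\le\min\{1,K/L\}$,
\begin{equation}\label{pasos}
J\le1+Ct\,\min\{n^4W^2,\ n^2WK/L\},\qquad W=O(b).
\end{equation}
Put $\delta=\varepsilon^2/(8\pi J^2)$. We choose successively
\begin{itemize}
\item the least power of two $\Lambda$ which satisfies (\ref{Lambda}) and $4\gamma/\Lambda\le\delta/3$,
\item the largest power of two $\kappa\le1$ with $6\Lambda\kappa/\gamma^2\le\delta/3$,
\item the least $M$ with $3\ell\,16^{-M-1}\le\delta/3$.
\end{itemize}
Then $\gamma$, $J$, $1/\delta$, $\Lambda$ and $1/\kappa$ are $2^{O(b)}$, while $\ell$ and $M$ are $O(b)$.

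Theorem \ref{teorlocalfd} gives $\|\tilde S_M-e^{-\ii kH}\|\le\delta$. By Theorem \ref{teorcirc} and (C4), there is a circuit $\mathcal U_1$ with $n\poly(b)$ gates such that
\[
\|\mathcal U_1(f\otimes\ket0)-e^{-\ii kH}f\otimes\ket0\|\le\sqrt{2\pi\delta}\,\|f\|=\frac\varepsilon{2J}\|f\| .
\]
We apply this to the exact states $e^{-\ii rkH}f$, $0\le r<J$. As $\mathcal U_1$ is unitary, a telescoping sum shows that $\mathcal U_1^J$, with the same ancillas in all the steps, has error at most $\varepsilon/2$. It contains $2^{O(b)}$ computed rotations, and realizing each of them with error $2^{-Cb}$, for $C$ large enough, adds at most $\varepsilon/2$. The number of gates is $Jn\poly(b)$, and (\ref{pasos}) yields (\ref{coste}).
\end{proof}

\begin{remark}
The result concerns the asymptotic dependence on the resolution and the accuracy. The first term of the minimum in (\ref{coste}) is the smaller one only when $N^{1/3}/L>n^2$, and at a fixed resolution the methods in \cite{Bab,FMM} have a lower power of $n$. We have not optimized the constants or the logarithms, we do not claim that the exponent $5$ is optimal, and the circuit has not been tested numerically. As usual in Hamiltonian simulation, the preparation of the initial state is not counted.
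\end{remark}

\section{Results in the continuum}

We return to the original variables. Besides (\ref{ham}), we consider the operator $\mathcal H_\infty=-\frac12\Delta+\mathcal V_\infty$ on $L^2(\mathbb R^{3\eta})$, which is defined in the same way with $v_\infty(x)=1/|x|$. When comparing with it, functions on the cell are extended by zero, so that $P$ is also an orthogonal projection of $L^2(\mathbb R^{3\eta})$.

The periodic function $v_1$ solves $-\Delta v_1=4\pi(\delta_0-1)$, and so $v_1(x)-1/|x|$ is bounded on $[-1/2,1/2]^3$. By scaling,
\begin{equation}\label{ewald}
\big|v_L(x)-1/|x|\big|\le C/L,\qquad x\in[-L/2,L/2]^3 .
\end{equation}
Hardy's inequality in the variable $x_i$, applied after a cutoff in the periodic case, then gives
\begin{equation}\label{hardy}
\|\mathcal V_L\varphi\|\le\beta\|\varphi\|_{H^1},\qquad\beta=C_0n^2,\quad1\le L\le\infty,
\end{equation}
where $\|\varphi\|_{H^1}^2=\|\varphi\|^2+\|\nabla\varphi\|^2$ and $C_0\ge1$ is absolute. In particular, $\mathcal H_L$ is self-adjoint on $H^2$ with form domain $H^1$ \cite{RS}. A rough estimate of the error in space is now sufficient, because $K$ and $L$ are only paid for through their logarithms.

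\begin{theorem}\label{teorespacio}
Let $\|\varphi_0\|\le1$, $\|\varphi_0\|_{H^1}\le E$ and $E_1=E+2\beta$. In the periodic case,
\begin{equation}\label{errper}
\|e^{-\ii t\mathcal H_L}\varphi_0-e^{-\ii tH_{L,K}}P\varphi_0\|\le E_1\Big(\frac LK+\sqrt{\frac{\beta tL}K}\Big).
\end{equation}
In the whole space, if also $\||x|\varphi_0\|\le E$ and $|x_j|\le L/4$ for $j>\eta$, then
\begin{equation}\label{errlibre}
\|e^{-\ii t\mathcal H_\infty}\varphi_0-e^{-\ii tH_{L,K}}P\varphi_0\|\le CE_1\Big(\frac{1+t}L+\frac LK+\sqrt{\frac{\beta tL}K}\Big).
\end{equation}
\end{theorem}

\begin{proof}
The exact flows and the Galerkin flow conserve $\|\varphi\|$ and $\frac12\|\varphi\|_{H^1}^2+\langle\varphi,\mathcal V_L\varphi\rangle$. By (\ref{hardy}), this implies $(\|\varphi(t)\|_{H^1}-\beta)^2\le(E+\beta)^2$. Hence the $H^1$ norms stay below $E_1$.

In the periodic case, let $\varphi$ be the exact solution. Then $\|(I-P)\varphi(t)\|\le E_1L/(2\pi K)$. The difference $\epsilon(t)=P\varphi(t)-e^{-\ii tH_{L,K}}P\varphi_0$ vanishes at $t=0$, satisfies $\|\epsilon\|_{H^1}\le2E_1$ and solves $\ii\dot\epsilon=H_{L,K}\epsilon+P\mathcal V_L(I-P)\varphi$. Therefore
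\[
\frac d{dt}\|\epsilon\|^2\le2\|\mathcal V_L\epsilon\|\,\|(I-P)\varphi\|\le\beta E_1^2\frac LK,
\]
and (\ref{errper}) follows.

In the whole space, let $\varphi(t)=e^{-\ii t\mathcal H_\infty}\varphi_0$ and $\chi(x)=\chi_0(|x|/L)$, $x\in\mathbb R^{3\eta}$. Here $\chi_0$ is a fixed smooth function with values in $[0,1]$, equal to $1$ on $[0,1/8]$ and to $0$ on $[1/4,\infty)$. We have $|\nabla\chi|\le C/L$ and $|\Delta\chi|\le C\eta/L^2$, so that
\[
r=\nabla\chi\cdot\nabla\varphi+\tfrac12(\Delta\chi)\varphi\qquad\mbox{satisfies}\qquad\|r\|\le CE_1/L .
\]
The function $(1-\chi)\varphi$ solves the equation in the whole space with source $-r$. The function $\chi\varphi$ solves the periodic equation with source $r+(\mathcal V_\infty-\mathcal V_L)\chi\varphi$. On the support of $\chi$, $|x_i-x_j|\le L/2$ for all pairs, and (\ref{ewald}) gives $|\mathcal V_\infty-\mathcal V_L|\le Cn^2/L$. Since $\|(1-\chi)\varphi_0\|\le8E/L$, the variation-of-constants formula yields
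\[
\|(1-\chi)\varphi(t)\|+\|\chi\varphi(t)-e^{-\ii t\mathcal H_L}\chi\varphi_0\|+\|P(1-\chi)\varphi_0\|\le CE_1\frac{1+t}L .
\]
It only remains to apply (\ref{errper}) to $\chi\varphi_0$, whose $H^1$ norm is at most $CE$.
\end{proof}

\begin{theorem}\label{teorcont}
Let $E\ge1$, $t>0$ and $0<\varepsilon<1$, and assume that $|x_j|\le E$ for $j>\eta$. There exist $L$, $K$ and a circuit $\mathcal U$ with
\[
n^5(1+t)\,\poly\Big(\log\frac{nE(2+t)}\varepsilon\Big)
\]
gates such that
\[
\|\mathcal U(P\varphi_0\otimes\ket0)-e^{-\ii t\mathcal H_\infty}\varphi_0\otimes\ket0\|\le\varepsilon
\]
for every unit vector $\varphi_0\in H^1(\mathbb R^{3\eta})$ with $\|\varphi_0\|_{H^1}\le E$ and $\||x|\varphi_0\|\le E$. For a given periodic cell, the same holds for $\mathcal H_L$ under the sole condition $\|\varphi_0\|_{H^1}\le E$, with an additional factor $L$ inside the logarithm.
\end{theorem}

\begin{proof}
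With a large enough absolute constant $C$, take
\[
L=\frac{CE_1(1+t)}\varepsilon,\qquad K=\Big\lceil\frac{CL\beta E_1^2(1+t)}{\varepsilon^2}\Big\rceil,
\]
keeping the given $L$ in the periodic case. Then Theorem \ref{teorespacio} applies and gives an error of at most $\varepsilon/2$. We use Theorem \ref{teorglobal} with tolerance $\varepsilon/2$. As $L$ and $N$ are bounded by polynomials in the parameters of the statement, $b$ is at most a constant times the logarithm which appears there.
\end{proof}

\begin{remark}
The bound of order $1/4$ in \cite{FWS}, for data in $H^2$, leads to a number of steps proportional to $\varepsilon^{-4}$. The algorithm of \cite{BBMN}, combined with any algebraic estimate of the error in space, also gives a power of $1/\varepsilon$. Theorem \ref{teorcont} replaces these powers by a power of $\log(1/\varepsilon)$, and the kinetic energy and the spatial extent of the initial state only enter through their logarithms.
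\end{remark}

\begin{thebibliography}{99}

\bibitem{BBMN} R. Babbush, D. W. Berry, J. R. McClean and H. Neven, Quantum simulation of chemistry with sublinear scaling in basis size, npj Quantum Inf. 5 (2019), 92.

\bibitem{Bab} R. Babbush, W. J. Huggins, D. W. Berry et al., Quantum simulation of exact electron dynamics can be more efficient than classical mean-field methods, Nat. Commun. 14 (2023), 4058.

\bibitem{BGSL} S. Becker, N. Galke, R. Salzmann and L. van Luijk, Convergence rates for the Trotter splitting for unbounded operators, Found. Comput. Math.

\bibitem{BC} D. W. Berry and A. M. Childs, Black-box Hamiltonian simulation and unitary implementation, Quantum Inf. Comput. 12 (2012), 29--62.

\bibitem{BCCKS} D. W. Berry, A. M. Childs, R. Cleve, R. Kothari and R. D. Somma, Simulating Hamiltonian dynamics with a truncated Taylor series, Phys. Rev. Lett. 114 (2015), 090502.

\bibitem{FMM} D. W. Berry, K. Wan, A. D. Baczewski et al., Quantum simulation of electronic structure via quantum fast multipole method, arXiv preprint (2025).

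\bibitem{Bou} J. Bourgain, Fourier transform restriction phenomena for certain lattice subsets and applications to nonlinear evolution equations I, Geom. Funct. Anal. 3 (1993), 107--156.

\bibitem{BFHJY} D. Burgarth, P. Facchi, A. Hahn, M. Johnsson and K. Yuasa, Strong error bounds for Trotter and Strang-splittings and their implications for quantum chemistry, Phys. Rev. Research 6 (2024), 043155.

\bibitem{CR} B. Cano and N. Reguera, Order reduction and how to avoid it when Lawson methods integrate reaction-diffusion boundary value problems, arXiv preprint (2019).

\bibitem{CLLLZ} A. M. Childs, J. Leng, T. Li, J.-P. Liu and C. Zhang, Quantum simulation of real-space dynamics, Quantum 6 (2022), 860.

\bibitem{FW} D. Fang and X. Wu, Trotterization with many-body Coulomb interactions: convergence for general initial conditions and state-dependent improvements, arXiv:2604.07704.

\bibitem{FWS} D. Fang, X. Wu and A. Soffer, On the Trotter error in many-body quantum dynamics with Coulomb potentials, arXiv:2507.22707.

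\bibitem{GSLW} A. Gily\'en, Y. Su, G. H. Low and N. Wiebe, Quantum singular value transformation and beyond: exponential improvements for quantum matrix arithmetics, Proc. STOC 2019, 193--204; arXiv:1806.01838.

\bibitem{GR} L. Grover and T. Rudolph, Creating superpositions that correspond to efficiently integrable probability distributions, arXiv:quant-ph/0208112.

\bibitem{KH} A. Kalev and I. Hen, Quantum algorithm for simulating Hamiltonian dynamics with an off-diagonal series expansion, Quantum 5 (2021), 426.

\bibitem{Kas} I. Kassal, S. P. Jordan, P. J. Love, M. Mohseni and A. Aspuru-Guzik, Polynomial-time quantum algorithm for the simulation of chemical dynamics, Proc. Natl. Acad. Sci. USA 105 (2008), 18681--18686.

\bibitem{Kato} T. Kato, Wave operators and similarity for some non-selfadjoint operators, Math. Ann. 162 (1966), 258--279.

\bibitem{KWBA} I. D. Kivlichan, N. Wiebe, R. Babbush and A. Aspuru-Guzik, Bounding the costs of quantum simulation of many-body physics in real space, J. Phys. A 50 (2017), 305301.

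\bibitem{Law} J. D. Lawson, Generalized Runge-Kutta processes for stable systems with large Lipschitz constants, SIAM J. Numer. Anal. 4 (1967), 372--380.

\bibitem{LW} G. H. Low and N. Wiebe, Hamiltonian simulation in the interaction picture, arXiv:1805.00675.

\bibitem{RS} M. Reed and B. Simon, Methods of Modern Mathematical Physics II: Fourier Analysis, Self-Adjointness, Academic Press, 1975.

\bibitem{Su} Y. Su, D. W. Berry, N. Wiebe, N. Rubin and R. Babbush, Fault-tolerant quantum simulations of chemistry in first quantization, PRX Quantum 2 (2021), 040332.

\bibitem{TAWL} Y. Tong, D. An, N. Wiebe and L. Lin, Fast inversion, preconditioned quantum linear system solvers, fast Green's-function computation, and fast evaluation of matrix functions, Phys. Rev. A 104 (2021), 032422.

\end{thebibliography}
\end{document}
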